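\documentclass[oneside,leqno,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newenvironment{proof}{\par\noindent{\bf Proof.} }{\hfill$\square$\par\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}

\title{Herz's Convolution Problem for Semisimple Groups of Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every bounded operator on $L_p(G)$, $1<p<\infty$, that commutes
with left translations lies in the weak$^*$ closed span of the right
translations, when $G$ is $SL(3;\R)$ or any other semisimple group of rank two
over a local field. This solves Herz's problem for those groups, although the
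approximation properties behind the earlier solutions fail for $SL(3;\R)$.
In arbitrary rank $r$ we obtain the same conclusion when $\max(p,p')\geq r$.
The proof compares radial cutoffs of a convolution kernel with its twists
along the parameters of the norm--preserving $L_p$ principal series.
\end{abstract}

\section{Introduction}\label{sec1}

A locally compact group $G$ has two natural $L_p$ analogs of its von Neumann
algebra. One is the algebra $CV_p(G)$ of {\em convolutors}, the bounded
operators on $L_p(G)$ that commute with left translations. The other is the
algebra $PM_p(G)$ of {\em pseudomeasures}, the weak$^*$ closed span of the
right translations. Clearly $PM_p(G)\subset CV_p(G)$, and for $p=2$ the
commutation theorem says that they coincide. The problem of deciding whether
\begin{equation}\label{herz}
CV_p(G)=PM_p(G)
\end{equation}
for the other exponents $1<p<\infty$ goes back to the work of Herz
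\cite{H2}, \cite{H3}, who proved (\ref{herz}) for amenable groups.

The later results cut off a convolutor by multipliers that tend to $1$. This
gives (\ref{herz}) for weakly amenable groups, and more generally for groups
with the approximation property of Haagerup and Kraus \cite{HK}; see Cowling
\cite{C2} and Daws--Spronk \cite{DS}. In particular it covers simple Lie
groups of real rank one. Connected simple Lie groups with finite center and
higher rank do not have that property, by Lafforgue--de la Salle \cite{LS} and
Haagerup--de Laat \cite{HL}. Vergara \cite{V} showed that they also lack its
$L_p$ version, for every $p$. As far as we know, (\ref{herz}) has been open for
each of these groups and each $p\ne2$.

Here we prove (\ref{herz}) for all $p$ when $G$ is semisimple of rank two.
Examples are $SL(3;F)$, $Sp(4;F)$ and $G_2(F)$ over any local field $F$, and
the groups $SO_0(2,n)$, $SU(2,n)$ and $Sp(2,n)$. For rank $r$ we prove it when
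$\max(p,p')\geq r$, where $\frac1p+\frac1{p'}=1$. We do not settle the
remaining exponents in rank $r\geq3$, nor Herz's problem for general locally
compact groups.

Our argument shares a normalization with the treatment of Banach norms in Wolf's paper
\cite[Sections 2 and 8]{W}. A principal series representation preserves the
$L_p$ norm exactly when its parameter lies in
$\mathbf{i}\mathfrak a^*+\frac2p\rho$, and Wolf controls a limit by keeping
every stage on that affine subspace. Here the same subspace appears in a limit of
operators instead of a limit of groups. Moving the parameter along the subspace
deforms a convolutor without changing its norm. Averages of the deformations
give cutoffs that are contractive, but that commute only with a minimal
parabolic subgroup. The work consists in restoring full invariance at a small
cost in norm.

Section \ref{sec2} recalls the principal series and estimates its spherical
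coefficients. Section \ref{sec3} reduces the problem to convolutors whose
kernels have a radial majorant in $L_p$. Section \ref{sec4} introduces the
contractive cutoff and the invariant cutoff, and Section \ref{sec5} shows that
they differ by $O(\eps^{1-r/p'})$ in operator norm. That estimate is the new
step. The main results, Theorems \ref{main} and \ref{kaplansky}, follow in
Section \ref{sec6}. Section \ref{sec7} extends the first of them to products
and direct limits, including adelic groups. Section \ref{sec8} gives a partial
result for the remaining exponents.

Several ingredients have a history. Bounding convolutions by coefficients of
the $L_p$ principal series is Herz's majorization principle \cite{H1}, which is
closely tied to the Kunze--Stein phenomenon \cite{C1}. Comparisons of the
Cartan and Iwasawa projections were used for maximal functions by Str\"omberg
\cite{St} and for singular integrals by Ionescu \cite{I}. Exponential cutoffs
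in a length function go back to Haagerup \cite{Ha}.

\section{Principal Series and Their Coefficients}\label{sec2}

By {\em semisimple group} we mean either a connected semisimple Lie group with
finite center, or the group of rational points of a connected semisimple
algebraic group over a nonarchimedean local field. {\em Rank} means real rank
or split rank, respectively. Let $S$ be such a group, of rank $r\geq1$. It is
unimodular. Constants $C$ depend only on $S$ and on the exponents under
discussion.

Fix a minimal parabolic subgroup $P=MN$, where $M$ is the full Levi component,
and let $\overline N$ be the opposite unipotent radical. Fix a maximal compact
subgroup $K$ adapted to $M$, special in the nonarchimedean case. Then $S=PK$
and $S=KM^+K$. Here $M$ modulo its maximal compact subgroup is $\R^r$ or
$\Z^r$, and $M^+$ corresponds to the closed positive chamber. Define
\begin{equation}\label{def-w}
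\delta(b)=\bigl|\det Ad(b)|_{\mathfrak n}\bigr|,\qquad
w(bu)=\delta(b)\ \ (b\in P,\ u\in K),\qquad h=\log w .
\end{equation}
In the real case $\delta=e^{2\rho}$.

We use three classical facts; see \cite[Ch.~I, \S5 and Ch.~IV, \S6]{He} and
\cite[Sections I and II]{Wa}. First, normalize the Haar measures suitably, with
$K$ of mass $1$. If $f$ is continuous and $f(bx)=\delta(b)f(x)$ for $b\in P$,
then
\begin{equation}\label{integral}
\int_Kf(ug)\,du=\int_Kf(u)\,du=\int_{\overline N}f(\bar n)\,d\bar n
\qquad(g\in S).
\end{equation}
Second,
\begin{equation}\label{c-function}
w\text{ is bounded on }\overline N,\quad\text{and}\quad
\int_{\overline N}w(\bar n)^\theta\,d\bar n<\infty\ \text{ for }\theta>\tfrac12 .
\end{equation}
Third, if $f\geq0$ is bi--$K$--invariant then
\begin{equation}\label{cartan}
\int_Sf(g)\,dg\leq C\int_{M^+}f(m)\delta(m)\,dm .
\end{equation}

Define
\begin{equation}\label{def-l}
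\ell(g)=\sup_{x\in S}|h(xg)-h(x)|=\max_{u\in K}|h(ug)| .
\end{equation}
This function is continuous and bi--$K$--invariant, and it satisfies
$\ell(g^{-1})=\ell(g)$ and $\ell(gg')\leq\ell(g)+\ell(g')$.

\begin{lemma}\label{length}
The difference $\ell-\log\delta$ is bounded on $M^+$. The function $\ell$ is
proper, and
\begin{equation}\label{volume}
\operatorname{vol}\{g\mid j\leq\ell(g)<j+1\}\leq C(1+j)^{r-1}e^j
\qquad(j=0,1,2,\dots).
\end{equation}
\end{lemma}

\begin{proof}
Let $d=\dim\mathfrak n$ and let $\mathfrak s$ be the Lie algebra of $S$. Give
$\bigwedge^d\mathfrak s$ a $K$--invariant norm, and let $v$ span
$\bigwedge^d\mathfrak n$. Then $w(x)=\|v\|/\|x^{-1}v\|$. On the positive
chamber of the split torus, the absolute values of the weights of
$\bigwedge^d\mathfrak s$ lie between $\delta^{-1}$ and $\delta$. Since $M$ is
compact modulo that torus, $m$ and $m^{-1}$ have operator norm at most
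$C\delta(m)$ for $m\in M^+$. Thus $\ell(m)\leq\log\delta(m)+C$. Taking $u=1$ in
(\ref{def-l}) gives $\ell(m)\geq\log\delta(m)$. On the chamber $\log\delta$ is
a linear function comparable to the norm, so the other assertions follow from
$S=KM^+K$ and (\ref{cartan}).
\end{proof}

Let $\pi_\theta$ be the principal series representation of $S$, by right
translation, on functions with $f(bx)=\delta(b)^\theta f(x)$. By
(\ref{integral}) it preserves the norm of $L_q(K)$ when
$\operatorname{Re}\theta=1/q$. This is the $L_q$ condition of
\cite[Section 2]{W}, on the line through $\rho$. For the same reason
integration over $K$ pairs $\pi_\theta$ invariantly with $\pi_{1-\theta}$. Thus
the spherical coefficient
\begin{equation}\label{def-phi}
\varphi_\theta(g)=\int_Kw(ug)^\theta\,du
\quad\text{satisfies}\quad
\varphi_\theta(g)=\varphi_{1-\theta}(g^{-1})\ \text{ and }\ \varphi_1=1 .
\end{equation}
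If $x=bu$ then $w(xg)/w(x)=w(ug)$. So if $f\geq0$ is left $K$--invariant and
$\theta$ is real, then
\begin{equation}\label{average}
\int_Sf(g)\Bigl(\frac{w(xg)}{w(x)}\Bigr)^\theta dg
=\int_Sf(g)\varphi_\theta(g)\,dg\qquad\text{for every }x\in S .
\end{equation}

We need the following known bounds up to the walls of the chamber and with no
polynomial factor, so we include the proof.

\begin{lemma}\label{coefficients}
If $\theta>\frac12$ then $\varphi_\theta\leq Ce^{(\theta-1)\ell}$. If
$0<\tau<\frac12$ then $\varphi_\tau\leq Ce^{-\tau\ell}$.
\end{lemma}

\begin{proof}
Let $\frac12<\theta\leq1$ and $m\in M^+$. Apply (\ref{integral}) to
$x\mapsto w(xm)^\theta w(x)^{1-\theta}$ and replace $\bar n$ by
$m\bar nm^{-1}$. This gives
\[
\varphi_\theta(m)=\delta(m)^{\theta-1}\int_{\overline N}
w(\bar n)^\theta\,w(m\bar nm^{-1})^{1-\theta}\,d\bar n
\leq C\delta(m)^{\theta-1}
\]
by (\ref{c-function}). Now use Lemma \ref{length} and bi--$K$--invariance. If
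$\theta>1$ then $w(ug)\leq e^{\ell(g)}$ gives
$\varphi_\theta\leq e^{(\theta-1)\ell}\varphi_1$. The second assertion follows
from the first by (\ref{def-phi}).
\end{proof}

\section{Convolutors and Their Kernels}\label{sec3}

All groups are locally compact and second countable, and $L_p(G)$ is taken with
respect to left Haar measure. Write $L(g)$ for left translation and $R(g)$ for
right translation, the latter scaled to be an isometry. The weak$^*$ topology
on the bounded operators is defined by the functionals
\[
T\mapsto{\sum}_i\langle TF_i,F_i'\rangle,\qquad
{\sum}_i\|F_i\|_p\|F_i'\|_{p'}<\infty .
\]
On bounded sets it is the weak operator topology. Transposition is an isometric
weak$^*$ homeomorphism that carries $CV_p(G)$ onto $CV_{p'}(G)$ and $PM_p(G)$
onto $PM_{p'}(G)$. So we may and do assume, through Section \ref{sec5}, that
\begin{equation}\label{p-range}
1<p<2 .
\end{equation}

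In order to handle products we carry along a second group $H$. Put
$E=L_p(H)$, so that $L_p(S\times H)=L_p(S;E)$. If $\kappa$ is a norm continuous
function from $S$ to the bounded operators on $E$, define
\begin{equation}\label{def-B}
\kappa^\sharp(g,\xi)=\max_{u,v\in K}\|\kappa(ugv)\xi\|\quad(\xi\in E),\qquad
B(\kappa)=\sup_{\|\xi\|\leq1}
\Bigl(\int_S\kappa^\sharp(g,\xi)^p\,dg\Bigr)^{1/p}.
\end{equation}

\begin{definition}{\em
An operator $T\in CV_p(S\times H)$ is {\em regular} if there is a norm
continuous $\kappa:S\to CV_p(H)$ such that $B(\kappa)<\infty$ and
\[
(TF)(x)=\int_S\kappa(x^{-1}y)F(y)\,dy\qquad\text{for }F\in C_c(S;E).
\]
We call $\kappa$ the {\em kernel} of $T$.}
\end{definition}

\begin{lemma}\label{regularize}
Every $T_0\in CV_p(S\times H)$ is a strong limit of regular convolutors of norm
at most $\|T_0\|$.
\end{lemma}

\begin{proof}
Let $f\in C_c(S)$ with $f\geq0$ and $\int f=1$. The operator
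$(R(f)F)(x)=\int f(x^{-1}y)F(y)\,dy$ is a contraction in $CV_p(S\times H)$, and
it tends strongly to the identity as the support of $f$ shrinks. So it suffices
to show that $T=R(f)^2\,T_0\,R(f)^2$ is regular.

Put $\check f(x)=f(x^{-1})$. For $\xi\in E$ define
\begin{equation}\label{def-k1}
\Psi_\xi=T_0(\check f\otimes\xi)\in L_p(S;E),\qquad
\kappa_1(g)\xi=(R(f)\Psi_\xi)(g^{-1})=\int_Sf(gy)\Psi_\xi(y)\,dy .
\end{equation}
Then $\|\Psi_\xi\|\leq\|T_0\|\,\|f\|_p\|\xi\|$. Translation of $f$ is
continuous in $L_{p'}(S)$, so $\kappa_1$ is norm continuous. Its values commute
with the left translations of $H$ because $T_0$ does. Since $S$ is unimodular,
the function $a_\xi(g)=\|\kappa_1(g)\xi\|$ satisfies
$\|a_\xi\|_p\leq\|\Psi_\xi\|$.

If $F\in C_c(S;E)$ then $R(f)F=\int L(y)(\check f\otimes F(y))\,dy$. As
$R(f)T_0$ commutes with $L(y)$, it follows that $R(f)T_0R(f)$ has kernel
$\kappa_1$. Thus $T$ has kernel $\kappa=f*\kappa_1*f$. Choose a
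bi--$K$--invariant $f_0\in C_c(S)$ with $f_0\geq f$. From
\[
\kappa(ugv)=\iint f(us)\,\kappa_1(s^{-1}gt^{-1})\,f(tv)\,ds\,dt
\]
we get
\begin{equation}\label{majorant}
\kappa^\sharp(\cdot\,,\xi)\leq f_0*a_\xi*f_0 .
\end{equation}
Hence $B(\kappa)\leq\|f_0\|_1^2\,\|f\|_p\,\|T_0\|$.
\end{proof}

\section{The Two Cutoffs}\label{sec4}

Let $T$ be regular with kernel $\kappa$. If $c$ is a measurable function on
$S\times S$, write
\begin{equation}\label{def-Tc}
(T[c]F)(x)=\int_Sc(x,y)\,\kappa(x^{-1}y)F(y)\,dy .
\end{equation}

For real $t$, multiplication by $w^{\mathbf it}$ is an isometry of $L_p(S;E)$.
Conjugation by it twists $R(g)$ by the cocycle $(w(xg)/w(x))^{\mathbf it}$,
which is the twist that takes $\pi_{1/p}$ to $\pi_{1/p+\mathbf it}$. We average
along this line of parameters. For $\eps>0$ define the {\em horospherical
cutoff} by the strongly convergent integral
\begin{equation}\label{def-horo}
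T^\eps=\frac1\pi\int_{-\infty}^\infty
w^{-\mathbf it}\,T\,w^{\mathbf it}\ \frac{\eps\,dt}{\eps^2+t^2}\ .
\end{equation}
The Cauchy density has mass $1$ and Fourier transform $e^{-\eps|s|}$. Pairing
with compactly supported functions and using Fubini's Theorem, we see that
\begin{equation}\label{horo}
\|T^\eps\|\leq\|T\|\quad\text{and}\quad
T^\eps=T\bigl[e^{-\eps|h(y)-h(x)|}\bigr]\ \text{ on }C_c(S;E).
\end{equation}

In general $T^\eps$ is not a convolutor. Its invariant counterpart is the
{\em radial cutoff}
\begin{equation}\label{def-radial}
T_\eps=T\bigl[e^{-\eps\ell(x^{-1}y)}\bigr].
\end{equation}
The discrepancy between the two is measured by
\begin{equation}\label{def-beta}
\beta(x,y)=\ell(x^{-1}y)-\bigl(h(y)-h(x)\bigr)\geq0 .
\end{equation}
In formulas on $S\times S$ we abbreviate $\ell(x^{-1}y)$ to $\ell$ and
$\beta(x,y)$ to $\beta$.

\begin{lemma}\label{difference}
If $0<\eps\leq\gamma$ then
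$\ 0\leq e^{-\eps|h(y)-h(x)|}-e^{-\eps\ell}
\leq\frac\eps\gamma\,e^{-\eps\ell+\gamma\beta}$.
\end{lemma}

\begin{proof}
We have $\ell-\beta\leq|h(y)-h(x)|\leq\ell$. So the difference lies between $0$
and $e^{-\eps\ell}(e^{\eps\beta}-1)$. By convexity
$e^{\eps\beta}-1\leq\frac\eps\gamma(e^{\gamma\beta}-1)$.
\end{proof}

\section{$L_p$ Boundedness of the Radial Cutoffs}\label{sec5}

The function $\beta$ can be as large as $2\ell$. Nevertheless a small
exponential of $\beta$ costs nothing on $L_p$ when $p<2$. Using
(\ref{p-range}), fix $\gamma>0$ such that
\begin{equation}\label{exponents}
\tau:=\bigl(\tfrac14+\gamma\bigr)p<\tfrac12\,,\qquad\text{and note that}\qquad
\theta:=\tfrac14p'>\tfrac12\,.
\end{equation}

\begin{proposition}\label{estimate}
Let $\kappa$ be any norm continuous kernel with $B(\kappa)<\infty$. Let
$0<\eps\leq1$ and suppose that $|c|\leq e^{-\eps\ell+\gamma\beta}$. Then
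{\rm(\ref{def-Tc})} defines a bounded operator on $L_p(S;E)$, and
\[
\|T[c]\|\leq C\,B(\kappa)\,\eps^{-r/p'} .
\]
\end{proposition}

\begin{proof}
Write $e^{-\eps\ell+\gamma\beta}=e^{-\eps\ell-\beta/4}\,e^{(1/4+\gamma)\beta}$.
H\"older's inequality gives
\begin{equation}\label{holder}
\|(T[c]F)(x)\|\leq
\Bigl(\int_Se^{-\eps p'\ell-\theta\beta}\,dy\Bigr)^{1/p'}
\Bigl(\int_Se^{\tau\beta}\,\|\kappa(x^{-1}y)F(y)\|^p\,dy\Bigr)^{1/p}.
\end{equation}

In the first integral put $y=xg$. Then
$e^{-\theta\beta}=e^{-\theta\ell(g)}(w(xg)/w(x))^\theta$. By (\ref{average}),
Lemma \ref{coefficients} and (\ref{volume}), that integral is
\begin{equation}\label{first}
\begin{aligned}
\int_Se^{-(\eps p'+\theta)\ell(g)}\varphi_\theta(g)\,dg
&\leq C\int_Se^{-(1+\eps p')\ell(g)}\,dg\\
&\leq C\sum_{j\geq0}(1+j)^{r-1}e^{-\eps p'j}\ \leq\ C\eps^{-r},
\end{aligned}
\end{equation}
independently of $x$.

Next fix $y$, put $\xi=F(y)$, and integrate the second integrand of
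(\ref{holder}) over $x=yg$. Here
$e^{\tau\beta}=e^{\tau\ell(g)}(w(yg)/w(y))^\tau$. The function
$g\mapsto\kappa^\sharp(g^{-1},\xi)$ is bi--$K$--invariant. So (\ref{average})
and Lemma \ref{coefficients} give
\begin{equation}\label{second}
\begin{aligned}
\int_Se^{\tau\beta}\,\|\kappa(x^{-1}y)\xi\|^p\,dx
&\leq\int_S\kappa^\sharp(g^{-1},\xi)^p\,e^{\tau\ell(g)}\varphi_\tau(g)\,dg\\
&\leq C\int_S\kappa^\sharp(g^{-1},\xi)^p\,dg\ \leq\ C\,B(\kappa)^p\|\xi\|^p .
\end{aligned}
\end{equation}
Raise (\ref{holder}) to the power $p$, insert (\ref{first}), integrate over
$x$, and use Tonelli's Theorem and (\ref{second}). The result is
$\|T[c]F\|^p\leq C\eps^{-rp/p'}B(\kappa)^p\|F\|^p$.
\end{proof}

\begin{corollary}\label{compare}
Let $T$ be regular with kernel $\kappa$, and let $0<\eps\leq\gamma$.

{\rm 1.} $T_\eps$ is bounded. It is a norm limit of convolutors whose kernels
$S\to CV_p(H)$ are norm continuous and compactly supported.

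{\rm 2.} $\|T^\eps-T_\eps\|\leq C\,B(\kappa)\,\eps^{1-r/p'}$.

{\rm 3.} If $p'\geq r$ then the $T_\eps$ are uniformly bounded, and
$T_\eps\to T$ weak$^*$ as $\eps\to0$.
\end{corollary}

\begin{proof}
Since $\beta\geq0$, Proposition \ref{estimate} shows that $T_\eps$ is bounded.
Let $\chi_j$ be a continuous function of $\ell$ with values in $[0,1]$, equal
to $1$ for $\ell\leq j$ and to $0$ for $\ell\geq j+1$. Then
$\chi_je^{-\eps\ell}\kappa$ has compact support. Also
$(1-\chi_j)e^{-\eps\ell}\leq e^{-\eps j/2}e^{-\eps\ell/2}$, so by Proposition
\ref{estimate} the remainder tends to $0$ in norm as $j\to\infty$. That proves
(1).

Statement (2) follows from (\ref{horo}), Lemma \ref{difference} and Proposition
\ref{estimate}. If $p'\geq r$ it gives $\|T_\eps\|\leq\|T\|+CB(\kappa)$. For
continuous compactly supported $F$ and $F'$ we have
$\langle T_\eps F,F'\rangle\to\langle TF,F'\rangle$, because
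$e^{-\eps\ell}\to1$ uniformly on compact sets. Together with the uniform bound
this proves (3).
\end{proof}

\begin{remark}{\em
There is no conflict with \cite{LS}, \cite{HL} or \cite{V}. Our bound involves
$B(\kappa)$ as well as $\|T\|$, so it is not a bound on the multiplier norm of
$e^{-\eps\ell}$. The limits must be taken in order: first $\eps\to0$, and only
then the limit of Lemma \ref{regularize}.}
\end{remark}

\section{Convolutors as Pseudomeasures}\label{sec6}

\begin{theorem}\label{main}
Let $S$ be a semisimple group of rank $r$, and let $1<p<\infty$ with
$\max(p,p')\geq r$. Then $CV_p(S)=PM_p(S)$. More generally, if
$CV_p(H)=PM_p(H)$ then $CV_p(S\times H)=PM_p(S\times H)$. When $r\leq2$ these
statements hold for every $1<p<\infty$.
\end{theorem}

\begin{proof}
The case $p=2$ is classical, so by transposition we may assume $p<2$ and
$p'\geq r$.

The map $A\mapsto1\otimes A$, from operators on $E$ to operators on $L_p(S;E)$,
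is weak$^*$ continuous. For
$\langle(1\otimes A)F,F'\rangle=\int\langle AF(x),F'(x)\rangle\,dx$, and
$\int\|F(x)\|\,\|F'(x)\|\,dx\leq\|F\|_p\|F'\|_{p'}$. Thus the map carries
$CV_p(H)=PM_p(H)$ into $PM_p(S\times H)$. Now let $\kappa_0:S\to CV_p(H)$ be
norm continuous and compactly supported. The convolutor with kernel $\kappa_0$
is the weak$^*$ integral $\int R(g)\,(1\otimes\kappa_0(g))\,dg$, so it belongs
to $PM_p(S\times H)$.

Let $T$ be regular. Corollary \ref{compare}(1) now puts each $T_\eps$ in
$PM_p(S\times H)$, and Corollary \ref{compare}(3) then puts $T$ there. Lemma
\ref{regularize} extends this to every convolutor.
\end{proof}

For a single group the approximation does not increase the norm. This is an
$L_p$ form of Kaplansky's density theorem.

\begin{theorem}\label{kaplansky}
Let $S$ and $p$ be as in {\rm Theorem \ref{main}}. Then the operators $R(f)$,
with $f\in C_c(S)$ and $\|R(f)\|\leq1$, are weak$^*$ dense in the unit ball of
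$CV_p(S)$.
\end{theorem}

\begin{proof}
For $p=2$ this is Kaplansky's theorem, so again assume $p<2$ and $p'\geq r$.
Let $T$ be regular, with scalar kernel $\kappa$. We claim that
$\|T^\eps-T_\eps\|\to0$, even when $p'=r$.

Split $\kappa=\chi_j\kappa+(1-\chi_j)\kappa$. By Lemma \ref{difference} and
Proposition \ref{estimate}, the second term contributes at most
$CB((1-\chi_j)\kappa)$ to that norm, uniformly in $\eps$. Since $\kappa$ is
scalar, this tends to $0$ as $j\to\infty$ by dominated convergence. On the
support of the first term the difference of the two cutoffs is at most
$1-e^{-\eps\ell}\leq\eps(j+1)$. So the first term contributes at most
$\eps(j+1)\|\chi_j\kappa\|_1$. The claim follows.

Thus $\limsup\|T_\eps\|\leq\|T\|$. Suppose $\|T\|<1$. By Corollary
\ref{compare}, $T$ is then in the weak$^*$ closure of the operators in the
statement. By Lemma \ref{regularize} and scaling, such $T$ are weak$^*$ dense
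in the unit ball.
\end{proof}

\section{Products and Direct Limits}\label{sec7}

\begin{lemma}\label{permanence}
Fix $1<p<\infty$.

{\rm 1.} If $G$ satisfies {\rm(\ref{herz})} and $Z$ is a compact normal
subgroup, then $G/Z$ satisfies {\rm(\ref{herz})}.

{\rm 2.} If $G=\varinjlim G_i$ is an increasing union of open subgroups that
satisfy {\rm(\ref{herz})}, then $G$ satisfies {\rm(\ref{herz})}.
\end{lemma}

\begin{proof}
For (1), let $Q$ be the projection of $L_p(G)$ onto $L_p(G/Z)$ given by
averaging over $Z$. If $T\in CV_p(G/Z)$ then $TQ\in CV_p(G)=PM_p(G)$.
Compression to $L_p(G/Z)$ is weak$^*$ continuous. It sends $R(g)$ to $R(gZ)$
and $TQ$ to $T$.

For (2), $L_p(G)$ is the $\ell_p$ sum of the spaces $L_p(xG_i)$, $x\in G/G_i$.
A convolutor $A$ of $G_i$ acts on each summand by way of left translation, and
this defines $\iota_i(A)\in CV_p(G)$. The map $\iota_i$ is isometric, and it is
weak$^*$ continuous as in the proof of Theorem \ref{main}. It sends right
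translations to right translations, so its image is in $PM_p(G)$. Let
$T\in CV_p(G)$ and let $T_i\in CV_p(G_i)$ be its compression to $L_p(G_i)$.
Then $\|\iota_i(T_i)\|\leq\|T\|$, and
$\langle\iota_i(T_i)F,F'\rangle=\langle TF,F'\rangle$ whenever $F$ and $F'$ are
supported in $G_i$. Hence $\iota_i(T_i)\to T$ weak$^*$.
\end{proof}

\begin{corollary}\label{examples}
The equality $CV_p(G)=PM_p(G)$ holds in the following cases.

{\rm 1.} $G$ is a connected semisimple Lie group with finite center, and each
simple factor has real rank at most $\max(p,p')$. In particular all $p$ are
allowed if each simple factor has real rank at most $2$.

{\rm 2.} $G$ is the adelic group of $SL(3)$, of $Sp(4)$ or of split $G_2$ over
a global field, and $1<p<\infty$.
\end{corollary}

\begin{proof}
Compact groups are amenable, so they satisfy (\ref{herz}). By Theorem
\ref{main} and induction, so does the product of a compact group with finitely
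many noncompact semisimple groups of rank at most $\max(p,p')$. The group in
(1) is the quotient of such a product by a finite central subgroup. The group
in (2) is an increasing union of open subgroups that are such products. Apply
Lemma \ref{permanence}.
\end{proof}

The algebra $PM_p(G)$ is the dual of the Fig\`a-Talamanca--Herz algebra of
coefficients of the regular representation on $L_p(G)$; see \cite{H3}. Its
bicommutant is $CV_p(G)$ by \cite{DS}. So for all the groups above every
convolutor is a continuous functional on that coefficient algebra, and the
bicommutant theorem holds for the regular representation on $L_p(G)$.

\section{The Other Exponents}\label{sec8}

Let $S$ have rank $r\geq3$. Theorem \ref{main} leaves open the exponents
$\frac r{r-1}<p<r$ with $p\ne2$. There the factor $\eps$ gained in Lemma
\ref{difference} does not offset the volume growth of the chamber in
(\ref{first}). The argument still shows that a counterexample would have to
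decay very nearly as slowly as membership in $L_p$ permits.

\begin{proposition}\label{remaining}
Let $2<p'<r$ and put $s=p\,(\frac r{p'}-1)$. Let $T_0\in CV_p(S)$, and suppose
that $\int_S|T_0f|^p(1+\ell)^s\,dg<\infty$ for every $f\in C_c(S)$. Then
$T_0\in PM_p(S)$.
\end{proposition}

\begin{proof}
Form $T$ and its kernel $\kappa$ as in Lemma \ref{regularize}. The function
$\ell$ is symmetric and subadditive, so (\ref{def-k1}) and (\ref{majorant})
show that $\widetilde\kappa=(1+\ell)^{s/p}\kappa$ has
$B(\widetilde\kappa)<\infty$. In (\ref{holder}) replace $\kappa$ by
$\widetilde\kappa$, and compensate with the factor
$(1+\ell)^{-sp'/p}=(1+\ell)^{p'-r}$ in the first integral. The bound
(\ref{first}) becomes
$C\sum_j(1+j)^{p'-1}e^{-\eps p'j}\leq C\eps^{-p'}$. With Lemma
\ref{difference} this gives $\|T^\eps-T_\eps\|\leq CB(\widetilde\kappa)$. The
proofs of Corollary \ref{compare}(3) and Theorem \ref{main} now apply without
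change.
\end{proof}

We do not know whether the weight can be removed. The method also says nothing
about lattices such as $SL(3;\Z)$, because Lemma \ref{regularize} depends on
smoothing over the compact group $K$.

\end{document}
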